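# A converse to the Watanabe–Yoshida inequality and sharp correlation bounds for polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Watanabe–Yoshida inequality keeps the Hilbert–Kunz multiplicity of a singular complete intersection above 1 by an exponentially small amount. We prove a converse for all unmixed singularities defined by boundedly many equations of bounded degree $D\le p$: the multiplicity tends to 1 exactly when the codimension of the singular locus tends to infinity. For cones in large characteristic the rate is exponential. The proof shows that almost all Jordan blocks of a polynomial on a truncated polynomial ring have maximal size. For elementary symmetric polynomials, the same phenomenon gives the bound $\exp(-cn/D^2)$ for the correlation between modular counting and polynomials of degree $D$ over $\mathbb F_p$. The order of this exponent is optimal. For counting modulo 3 over $\mathbb F_2$ we also obtain the asymptotically sharp constant.

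## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, let $S=k[x_1,\dots,x_n]$, and let $\mathfrak n=(x_1,\dots,x_n)$. For a power $q$ of $p$, put
$$M_q=S/(x_1^q,\dots,x_n^q).$$
A nonzero $f\in\mathfrak n$ acts on $M_q$ with Jordan blocks of size at most $q$. After division by $q^{n-1}$, the number of blocks tends to the *Hilbert–Kunz multiplicity* $e_{HK}$ of the hypersurface $f=0$, and the number of blocks of size $q$ tends to its *$F$-signature* $s$. Both invariants are defined for general local rings, and $s\le1\le e_{HK}$.

Watanabe and Yoshida [WY] asked how close to 1 the multiplicity of a singularity can be. Their conjectured inequality for quadrics was proved by Meng [Me], and again by Kahane [Ka] from the Ehrhart formula of [PSSY]. Together with [ES] (see also [CR]), it gives the following.

**Theorem 1.1** ([ES, Me, Ka]). *A singular complete intersection $R$ of dimension $d$ and characteristic $p>2$ satisfies $e_{HK}(R)\ge1+E_d/d!$, where $E_d$ is the Euler number.*

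Here $E_d/d!\sim2(2/\pi)^{d+1}$. It is natural to ask which singularities, besides quadrics, have multiplicity this close to 1.

We say that $R=(S/I)_{\mathfrak n}$ has *type* $(r,D)$ if $I\subseteq\mathfrak n$ is generated by $r$ polynomials of degree at most $D$. The number of variables is unrestricted. We write $g=g(R)$ for the least height of a prime at which $R$ is not regular.

**Theorem 1.2.** *Fix $r\ge1$ and $D\ge2$. Consider unmixed singular rings $R$ of type $(r,D)$, in any characteristics $p\ge\max(D,3)$.*

1. *Along a sequence of such rings, $e_{HK}(R)\to1$ if and only if $g\to\infty$. In that case $s(R)\to1$.*
2. *There is $C=C(r,D)$ such that, when the $r$ polynomials are homogeneous,*
$$\frac1C\,\frac{E_g}{g!}\le e_{HK}(R)-1\le e_{HK}(R)-s(R)\le Ce^{-\gamma/C},\qquad \gamma=\max\{\min(g,p),\,g^{1/(D-1)}\}.$$

The hypothesis $p\ge D$ cannot be dropped (Section 7.1). Part (1) comes from an analogue of Stillman's conjecture for Frobenius invariants.

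**Theorem 1.3.** *For all $r,D$ and $\varepsilon>0$ there is $B$ with the following property. If $R$ has type $(r,D)$ and $p\ge D$, there are a ring $R_0$ of type $(r,D)$ in at most $B$ variables and a flat local map $R_0\to R$, with complete intersection closed fiber, such that*
$$|e_{HK}(R)-e_{HK}(R_0)|\le\varepsilon\, e_{HK}(R_0),\qquad |s(R)-s(R_0)|\le\varepsilon\, s(R_0).$$

Over a finite field, the number of Jordan blocks of a form bounds the number of zeros of every polynomial with that leading form. This leads to our second group of results. For $P\in\mathbb F_p[x_1,\dots,x_n]$ and $z\in\mathbb C$, put
$$\operatorname{Cor}(P;z)=2^{-n}\sum_{x\in\{0,1\}^n}z^{|x|}\,\psi(P(x)),\qquad\psi(a)=e^{2\pi ia/p},$$
where $|x|$ is the number of ones in $x$.

The problem of bounding this sum at roots of unity goes back to Razborov [Ra] and Smolensky [Sm]. Bourgain [Bo] proved a bound $\exp(-n/C^D)$ in degree $D$; see also [VW]. That bound says nothing once $D\gg\log n$. Ivanov, Pavlovic and Viola [IPV] conjectured that symmetric polynomials are extremal over $\mathbb F_2$, which predicts an exponent of order $n/D^2$. We prove this prediction for every $p$.

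**Theorem 1.4.** *Let $\zeta$ be a root of unity whose order is not a power of $p$. There is $c=c(p,\zeta)>0$ such that, for all $n,D\ge1$ and all $P$ of degree at most $D$,*
$$|\operatorname{Cor}(P;\zeta)|\le\exp(-cn/D^2).$$

**Theorem 1.5.** *Let $p=2$ and let $q$ be a power of 2. Then*
$$\frac12\cos^n\!\Big(\frac{\pi}{3q}\Big)\le\max_{\deg P<q}\big|\operatorname{Cor}(P;e^{2\pi i/3})\big|\le\exp\Big(-\frac{\pi^2n}{18q^2}+\frac{3n}{q^3}\Big).$$

The two exponential rates agree up to a factor $1+O(1/q)$.

The Jordan block viewpoint is due to Han and Monsky [HM], and dimension arguments for correlation are due to Smolensky. We also recall, without having the text at hand, a recent preprint [C+] that passes the $\log n$ barrier for a different function, an XOR of majorities, by a rank argument. We claim no priority for passing that barrier, and our proofs do not use [C+].

## Outline

Section 2 fixes notation. Section 3 proves an inequality that contracts the non-free part of $M_q$ when variables are added. Section 4 deduces Theorems 1.2 and 1.3. Section 5, which can be read independently, proves Theorems 1.4 and 1.5. Section 6 proves a postponed lemma, and Section 7 contains final remarks.

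## 2. Notation and background

### 2.1. Frobenius invariants

Throughout, $q$ is a power of $p$, and $\mathfrak a^{[q]}$ is the ideal generated by the $q$-th powers of the elements of $\mathfrak a$. If $R=(S/I)_{\mathfrak n}$ has dimension $d$, then
$$e_{HK}(R)=\lim_q\frac{\dim M_q/IM_q}{q^d},\qquad s(R)=\lim_q\frac{\dim\,(I^{[q]}:I)M_q}{q^d}.\tag{2.1}$$
The second formula is the Fedder-type description of the splitting numbers [EY], and the limit exists by [Tu].

### 2.2. The defect of a tuple

Let $\mathbf f=(f_1,\dots,f_c)$ be elements of $\mathfrak n$, and let $F=f_1\cdots f_c$. Put
$$\mathfrak A_q=\mathfrak n^{[q]}+(\mathbf f)\ \subseteq\ \mathfrak B_q=(\mathfrak n^{[q]}:F^{q-1}).$$

**Definition 2.1.** The *defect* of $\mathbf f$ is
$$\nu_q(\mathbf f)=\frac{\dim\mathfrak B_q/\mathfrak A_q}{q^{n-c}}=\frac{\dim M_q/(\mathbf f)-\dim F^{q-1}M_q}{q^{n-c}}.$$

It is invariant under linear changes of coordinates and upper semicontinuous in the coefficients of $\mathbf f$. If $\mathbf f$ is a regular sequence defining $R$, then $\nu_q(\mathbf f)\to e_{HK}(R)-s(R)$.

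Regard $M_q$ as a module over $E=k[y_1,\dots,y_c]/(y_1^q,\dots,y_c^q)$, with $y_i$ acting as $f_i$. It is generated by $\dim M_q/(\mathbf f)$ elements. It has a free summand of rank $\dim F^{q-1}M_q$, because $E$ is self-injective with socle generated by $(y_1\cdots y_c)^{q-1}$.

### 2.3. Two known results

**Proposition 2.2** ([BTK, MR]). *The poset $\{0,\dots,p-1\}^m$ is a union of at most $2p^{m-1}/\sqrt m$ chains.*

Indeed, [BTK] gives a decomposition into as many chains as there are points in the largest rank, and [MR] bounds the size of that rank.

**Theorem 2.3** ([AH, Theorem A]). *There is a function $A(D,N)$, independent of $n$ and $k$, with the following property. If $f$ is a form of degree between 2 and $D$ whose critical locus $\{\nabla f=0\}$ has codimension at most $N$, then $f$ is a sum of at most $A(D,N)$ products of two forms of positive degree.*

## 3. The contraction inequality

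We first find a large ideal annihilating $\mathfrak B_q/\mathfrak A_q$. We then count monomials along chains. In this section $q\ge p$.

**Definition 3.1.** Put $\lambda_j=\sum_i(\partial f_i/\partial x_j)\,\tau_i\in S[\tau_1,\dots,\tau_c]$. Let $\mathfrak J(\mathbf f)$ be the ideal generated by $\mathbf f$ and by the coefficients of $(\tau_1\cdots\tau_c)^{p-1}$ in all products of $c(p-1)$ of the $\lambda_j$, with repetitions allowed.

For $c=1$ this is $(f)+(\partial_1f,\dots,\partial_nf)^{p-1}$. The next lemma is a variant of the differentiation argument used for $F$-pure thresholds, for instance in [BS].

**Lemma 3.2.** *For $\mathfrak J=\mathfrak J(\mathbf f)$ we have $(\mathfrak J^2)^{[q/p]}\,\mathfrak B_q\subseteq\mathfrak A_q$.*

*Proof.* We first show that every ideal $\mathfrak a\subseteq S$ satisfies
$$\mathfrak J\cdot(\mathfrak a^{[p]}:F^{p-1})\subseteq\mathfrak a^{[p]}+(\mathbf f).\tag{3.1}$$
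Suppose $bF^{p-1}\in\mathfrak a^{[p]}$, and let $u_1,\dots,u_n$ be new variables. Then
$$b(x+u)F(x+u)^{p-1}\in\mathfrak a^{[p]}+(\mathbf f)+(u_1^p,\dots,u_n^p)\subseteq S[u].$$
The ideal on the right is homogeneous in $u$ and stable under each $\partial/\partial u_j$. Modulo $(\mathbf f)$, the part of the left side of $u$-degree $N=c(p-1)$ is
$$b\prod_i\Big(\sum_ju_j\,\partial_jf_i\Big)^{p-1}.$$
Applying $\partial^N/\partial u_{j_1}\cdots\partial u_{j_N}$ gives $(p-1)!^c\,b$ times the coefficient of $(\tau_1\cdots\tau_c)^{p-1}$ in $\lambda_{j_1}\cdots\lambda_{j_N}$. Setting $u=0$ proves (3.1).

Flatness of Frobenius gives $\mathfrak B_q=(\mathfrak B_{q/p}^{[p]}:F^{p-1})$, where $\mathfrak B_1=\mathfrak n$. Iterating (3.1), we get
$$\mathfrak J\,\mathfrak J^{[p]}\cdots\mathfrak J^{[q/p]}\,\mathfrak B_q\subseteq\mathfrak A_q.$$
For $h,h'\in\mathfrak J$, the element $(hh')^{q/p}$ lies in this product of ideals, because $1+p+\dots+q/p^2\le q/p$. ∎

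Now divide the variables into two groups $x'$ and $y$, and let $\mathbf f'=\mathbf f|_{y=0}$, a tuple in $k[x']$.

**Theorem 3.3.** *We have $\nu_q(\mathbf f)\le\nu_q(\mathbf f')$. If $m$ of the variables $y$ satisfy $(y_1,\dots,y_m)^L\subseteq\mathfrak J(\mathbf f)$, then*
$$\nu_q(\mathbf f)\le\frac{4L}{p\sqrt m}\,\nu_q(\mathbf f').$$

*Proof.* Order the monomials $x'^\alpha y^\beta$ of $M_q$ lexicographically, reading $\beta$ first. The initial monomial of a nonzero element is its least monomial. Let $W$ be the set of monomials that are initial for the image of $\mathfrak B_q$ but not for the image of $\mathfrak A_q$. Then $|W|=\dim\mathfrak B_q/\mathfrak A_q$. Define $\mathfrak A'_q,\mathfrak B'_q,W'$ in the same way for $\mathbf f'$.

We claim that $x'^\alpha y^\beta\in W$ implies $x'^\alpha\in W'$. Suppose $b\in\mathfrak B_q$ has initial monomial $x'^\alpha y^\beta$. Taking the coefficient of $y^\beta$ in $bF^{q-1}=0$ shows that the coefficient of $y^\beta$ in $b$ lies in $\mathfrak B'_q$. So $x'^\alpha$ is initial for $\mathfrak B_q'$. If it were also initial in some $\sum a_if_i'$, with $a_i\in k[x']$, then $x'^\alpha y^\beta$ would be initial in $y^\beta\sum a_if_i$. This proves the claim, and hence the first inequality.

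Let $\mu$ be a monomial in $y_1,\dots,y_m$ of degree at least $2L$, and let $w\in W$. By Lemma 3.2, the monomial $\mu^{q/p}w$ is either zero in $M_q$ or initial for $\mathfrak A_q$. In both cases it is not in $W$.

Fix $\alpha$ and all base-$p$ digits of $\beta$, except for the digits of $\beta_1,\dots,\beta_m$ in the place $q/p$. The remaining choices form the poset $\{0,\dots,p-1\}^m$. We have just shown that $W$ meets each of its chains in at most $2L$ points. By Proposition 2.2, $W$ occupies at most a fraction $4L/(p\sqrt m)$ of this poset. Summing over $x'^\alpha\in W'$ and over the fixed digits finishes the proof. ∎

## 4. The converse inequality

We apply Theorem 3.3 to graded complete intersections, first in large characteristic and then for every $p\ge D$. A regularization argument then reduces arbitrary ideals to this case.

In Sections 4.1 and 4.2, the $f_i$ are forms of degrees $2\le D_i\le D$, and we put
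$$w=\sum_i(D_i-1),\qquad\Pi=\prod_iD_i.$$

### 4.1. Exponential decay

**Lemma 4.1.** *If $S/(\mathbf f)$ is a complete intersection of dimension $d\ge1$ and codimension $c$, regular away from the origin, then $\mathfrak n^{(p-1+d)w}\subseteq\mathfrak J(\mathbf f)$.*

We postpone the proof to Section 6.

**Theorem 4.2.** *Let $\mathbf f$ be a regular sequence defining $R$, and let $g=g(R)$. In every characteristic,*
$$e_{HK}(R)-s(R)\le\Pi\cdot2^{-t},\qquad t=\Big\lfloor\frac{\min(g,p)}{256w^2}\Big\rfloor.$$

*Proof.* Put $m=256w^2$ and choose general coordinates. For $0\le j\le t$, let $\mathbf f^{(j)}$ be the restriction of $\mathbf f$ to the first $c+jm$ variables. Since $jm\le g$, Bertini's theorem shows that $\mathbf f^{(j)}$ defines a complete intersection of dimension $jm$ that is regular away from the origin.

Since $jm\le p$, Lemma 4.1 lets us apply Theorem 3.3 with $L=2pw$ for $j\ge1$. This gives $\nu_q(\mathbf f^{(j)})\le\frac12\nu_q(\mathbf f^{(j-1)})$. Finally, $\nu_q(\mathbf f^{(0)})\le\Pi$ and $\nu_q(\mathbf f)\le\nu_q(\mathbf f^{(t)})$. ∎

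### 4.2. Decay in a fixed characteristic

Let $\rho(\mathbf f)$ be the least codimension of the critical locus of a nontrivial linear combination of forms $f_i$ of equal degree. The next lemma is an effective, generic version of the universality theorem of Kazhdan and Ziegler [KZ].

**Lemma 4.3.** *Suppose $p\ge D$ and $\rho(\mathbf f)\ge cm^{D-1}$. Then the map*
$$(v_1,\dots,v_m)\longmapsto\big(f_i(y_1v_1+\dots+y_mv_m)\big)_i$$
*from $(k^n)^m$ to the space of tuples of forms of degrees $D_i$ in $m$ variables is dominant.*

*Proof.* Write
$$\nabla f_i\Big(\sum_ay_av_a\Big)=\sum_{|\alpha|=D_i-1}G_{i\alpha}(v)\,y^\alpha.$$
There are $N\le cm^{D-1}$ vectors $G_{i\alpha}(v)\in k^n$. If they are independent for some $v$, then the differential of the map at $v$ is surjective, and we are done.

Suppose they are always dependent. Consider the variety of relations in $\mathbb P^{N-1}\times(k^n)^m$. Counting dimensions gives a fixed $\xi\ne0$ such that $\{v:\sum\xi_{i\alpha}G_{i\alpha}(v)=0\}$ has codimension less than $N$.

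The polynomial $G_{i\alpha}$ has multidegree $\alpha$ in $(v_1,\dots,v_m)$. Give the $v_a$ positive weights that separate these multidegrees, and let $\alpha$ have the highest weight among those with some $\xi_{i\alpha}\neq0$. Passing to the initial ideal preserves dimension, so the cone
$$\Big\{v:\sum_i\xi_{i\alpha}G_{i\alpha}(v)=0\Big\}$$
also has codimension less than $N$.

The same bound holds for its intersection with the diagonal $v_1=\dots=v_m$, with codimension taken in the diagonal. There $G_{i\alpha}=\binom{D_i-1}{\alpha}\nabla f_i$, and the multinomial coefficient is nonzero because $D_i-1<p$. Hence the critical locus of $\sum_i\xi_{i\alpha}f_i$ has codimension less than $N$, a contradiction. ∎

**Theorem 4.4.** *Put $m_0=64D^2$ and $K=m_0+m_0^{D-1}$. Suppose $p\ge D$ and*
$$\rho(\mathbf f)\ge c^D(1+tK)^{D-1}$$
*for an integer $t\ge0$. Then $\mathbf f$ is a regular sequence, and the ring $R$ it defines satisfies $e_{HK}(R)-s(R)\le c\,\Pi\,2^{-t}$.*

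*Proof.* We construct one tuple with small defect and compare $\mathbf f$ with it. Let
$$Q_i=\sum_{|\alpha|=D_i-1}u_\alpha\,y^\alpha,$$
where $y=(y_1,\dots,y_{m_0})$ and the $u_\alpha$ are further variables. This form involves at most $K$ variables. Let $h_i$ be the sum of $z_i^{D_i}$ and $t$ copies of $Q_i$. All summands, for all $i$, use disjoint sets of variables.

The derivatives of a copy of $Q_i$ generate an ideal containing $(y)^{D_i-1}$. So Theorem 3.3 applies with $L=Dp$ and $m=m_0$, and adding a copy of $Q_i$ multiplies the defect by at most $1/2$. Hence $\nu_q(h_i)\le D_i2^{-t}$.

For the tuple $\mathbf h$, each of the two normalized dimensions in Definition 2.1 is the product of the corresponding quantities for the $h_i$. The $i$-th factor is at most $D_i$, since $h_i$ is monic in $z_i$. Telescoping the difference of the products gives $\nu_q(\mathbf h)\le c\,\Pi\,2^{-t}$.

Regard $\mathbf h$ as a tuple in $m=c(1+tK)$ variables, and fix $q$. The regular sequences with defect at most $\nu_q(\mathbf h)$ form a nonempty open set of tuples. By Lemma 4.3, this set contains the restriction of $\mathbf f$ to some $m$-dimensional subspace. Thus $\mathbf f$ is a regular sequence, and $\nu_q(\mathbf f)\le\nu_q(\mathbf h)$ by Theorem 3.3. Let $q\to\infty$. ∎

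### 4.3. Proof of Theorem 1.3

We use the regularization procedure of [AH]. We maintain a list of $b$ forms of positive degree at most $D$. The generators of $I$ will always be polynomials in these forms, of weighted degree at most $D$ and without constant term. Initially the list consists of their homogeneous components.

Choose $\Phi(b)$ so that, for tuples of at most $b$ forms, the condition $\rho>\Phi(b)$ gives $e_{HK}-s\le\varepsilon$ in Theorem 4.4. Discard redundant linear forms from the list. Restrict the nonlinear forms to the common zero set of the linear ones.

Suppose the restricted tuple has $\rho\le\Phi(b)$. By Theorem 2.3, some nontrivial combination of listed forms of equal degree is a polynomial in the listed linear forms and at most $2A(D,\Phi(b))+b$ forms of smaller degree. Replace one form occurring in that combination by these new forms.

Each replacement decreases, in lexicographic order, the vector that counts the forms of degrees $D,D-1,\dots,1$. Given this vector, there are only finitely many possibilities for the next one. By König's lemma, the process ends with $b\le B(r,D,\varepsilon)$ forms $h_1,\dots,h_b$. By Theorem 4.4 they form a regular sequence, and $\bar S=(S/(\mathbf h))_{\mathfrak n}$ satisfies
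$$1-\varepsilon\le s(\bar S)\le e_{HK}(\bar S)\le1+\varepsilon.\tag{4.1}$$

The map $k[y_1,\dots,y_b]\to S$, $y_i\mapsto h_i$, is flat, and $I=I_0S$ for an ideal $I_0$ generated by $r$ polynomials of degree at most $D$. Put $R_0=(k[y]/I_0)_{(y)}$. Then $R_0\to R$ is flat with closed fiber $\bar S$.

By Section 2.2, the module $M_q$ over $E=k[y]/(y)^{[q]}$ has $\mu_q$ generators and a free summand of rank $a_q$, where
$$\mu_q/q^{n-b}\to e_{HK}(\bar S),\qquad a_q/q^{n-b}\to s(\bar S).$$
Flatness gives $(I^{[q]}:I)=\mathfrak cS$, where $\mathfrak c=(I_0^{[q]}:I_0)$. Therefore
$$a_q\dim E/I_0E\le\dim M_q/IM_q\le\mu_q\dim E/I_0E,$$
$$a_q\dim\mathfrak cE\le\dim\mathfrak cM_q\le\mu_q\dim\mathfrak cE.$$
Divide by $q^{\dim R}=q^{n-b}q^{\dim R_0}$ and use (2.1) and (4.1). ∎

### 4.4. Proof of Theorem 1.2

Let $\mathfrak p$ be a singular prime of height $g$. Since $R$ is unmixed, $e_{HK}(R)\ge e_{HK}(R_{\mathfrak p})$ by [Ku]. The right side is at least 2 if $g\le1$. For $g\ge2$ it is at least $1+\eta_g$, where $\eta_g>0$ depends only on $g$ [AE]. So $e_{HK}(R)\to1$ forces $g\to\infty$.

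Conversely, take $B$ from Theorem 1.3 and suppose $g>B$. If $R_0$ were singular, then by flatness $R$ would be singular at a prime minimal over the extension of the maximal ideal of $R_0$. Such a prime has height $\dim R_0\le B$. Hence $R_0$ is regular, $R$ is a complete intersection, and both $e_{HK}(R)$ and $s(R)$ are within $\varepsilon$ of 1. This proves (1).

For (2), fix the $B$ corresponding to $\varepsilon=1/2$. If $g\le B$, the inequalities follow from $1+\eta_g\le e_{HK}(R)\le D^r$, after enlarging $C$. The upper estimate here is Bézout's bound for the multiplicity.

If $g>B$, then $R$ is a complete intersection. The lower bound is Theorem 1.1 applied to $R_{\mathfrak p}$, after extending its residue field. After removing linear equations, $R$ is defined by a regular sequence $\mathbf f$ of $c\le r$ forms of degrees between 2 and $D$.

Let $Z$ be the critical locus of a nontrivial combination of forms $f_i$ of equal degree. The cone $Z\cap V(\mathbf f)$ lies in the singular locus, so $\dim Z-c\le n-c-g$. Thus $\rho(\mathbf f)\ge g$, and Theorems 4.2 and 4.4 give the upper bound. ∎

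## 5. Analysis of the correlation polynomial

In this section the ground field is $\mathbb F_p$. We fix a power $q$ of $p$ and put
$$\theta=\frac{2\pi}{pq},\qquad\kappa=1-\cos(\theta/2).$$
We first count the small Jordan blocks of an elementary symmetric polynomial. This bounds $\operatorname{Cor}(P;z)$ at the primitive $pq$-th roots of unity. Fixing variables extends the bound to the rays through these points, and the maximum principle gives a bound between the rays.

### 5.1. Jordan blocks of a symmetric polynomial

Let $\Lambda=\mathbb F_p[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2)$, and let $\sigma_l$ be the $l$-th elementary symmetric polynomial. In $\Lambda$ we have $\sigma_a\sigma_b=\binom{a+b}a\sigma_{a+b}$. So $\Lambda$ is a graded module over the divided power algebra $\Gamma$ in one variable.

Let $T\in\Gamma$ be the $q$-th divided power, which acts as $\sigma_q$. Then $T^p=0$, and $\Gamma$ is free over $\mathbb F_p[T]/(T^p)$. We call a Jordan block of $T$ *small* if its size is less than $p$.

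Call $U\subseteq\{1,\dots,n\}$ a *ballot set* if $|U\cap\{1,\dots,t\}|\le t/2$ for all $t$. For $i\le n/2$, let $B_i$ be the span of the monomials $x_U=\prod_{a\in U}x_a$ with $U$ ballot and $|U|\le i$. By the ballot theorem, $\dim B_i=\binom ni$.

The next lemma is a form of the rank theorem of Wilson and Frankl for inclusion matrices [Wi, Fr]. We include a proof.

**Lemma 5.1.** *If $j\le l\le n-j$, the multiplication map $(\Gamma\otimes B_j)_l\to\Lambda_l$ is injective. It is bijective if $j=\min(l,n-l)$.*

*Proof.* We first show that the ballot monomials generate $\Lambda$ over $\Gamma$. Work modulo $\Gamma_{>0}\Lambda$. There $\prod_a(1+zx_a)=1$, so for every set $V$ we have
$$\prod_{a\in V}(1+zx_a)=\prod_{a\notin V}(1-zx_a).$$
Thus $\sigma_t(x_a:a\in V)=0$ whenever $t>n-|V|$.

If $U$ is not ballot, there is $t$ such that $U_0=U\cap\{1,\dots,2t-1\}$ has $t$ elements. Take $V=U_0\cup\{2t,\dots,n\}$ and multiply the relation $\sigma_t(x_a:a\in V)=0$ by $x_{U\setminus U_0}$. This expresses $x_U$ through monomials of the same degree with a larger sum of indices. Descending induction on that sum and the graded Nakayama lemma show that $\Gamma\Lambda_{\le i}=\Gamma B_i$.

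Now let $i=\min(l,n-l)$. Identify $\Lambda_l$, through coefficients, with the functions on the slice $\{x\in\{0,1\}^n:|x|=l\}$. The element $\sigma_{l-|U|}x_U$ corresponds to the function $x_U$. The indicator of a point $V$ of the slice equals both $\prod_{a\in V}x_a$ and $\prod_{a\notin V}(1-x_a)$. So every function on the slice has degree at most $i$, and $(\Gamma\otimes B_i)_l\to\Lambda_l$ is onto.

Both sides have dimension $\binom nl$, so the map is bijective. Finally, $B_j\subseteq B_i$. ∎

**Proposition 5.2.** *The operator $T$ has at most $q\,(2\cos(\theta/2))^n$ small Jordan blocks on $\Lambda$.*

*Proof.* Decompose $\Lambda$ into graded blocks. Consider one of size $a<p$, generated by $v$ in degree $j$.

Suppose $2j+aq\le n$. By Lemma 5.1, $v$ lifts to $\tilde v\in(\Gamma\otimes B_j)_j$, and $T^av=0$ implies $T^a\tilde v=0$. Since $\Gamma\otimes B_j$ is free over $\mathbb F_p[T]/(T^p)$, we get $v\in T\Lambda$, a contradiction. Hence $2j+aq>n$.

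The pairing $\Lambda_l\times\Lambda_{n-l}\to\Lambda_n$ makes the module self-dual. So there is also a block of size $a$ generated in degree $n-j-(a-1)q$. Applying the same inequality to it, we find that the middle degree $\mu=j+(a-1)q/2$ of our block satisfies
$$|\mu-n/2|\le(q-1)/2.$$

Evaluate the centered Hilbert series of $\Lambda$ at $e^{i\theta}$. Blocks of size $p$ contribute zero, so
$$(2\cos(\theta/2))^n=\sum_{\text{small blocks}}\frac{\sin(\pi a/p)}{\sin(\pi/p)}\,\cos\big(\theta(\mu-n/2)\big).$$
Each fraction is at least 1. Each cosine is at least $\cos\big(\frac\pi2(1-\frac1q)\big)\ge1/q$. ∎

For $p=2$ we have $\Lambda=M_2$ over $\mathbb F_2$. In this case the proposition estimates the first value of the Hilbert–Kunz function of the hypersurface $\sigma_q=0$.

### 5.2. Roots of unity of order $pq$

**Theorem 5.3.** *If $\deg P<q$ and $\zeta$ is a primitive $pq$-th root of unity, then $|\operatorname{Cor}(P;\zeta)|\le\cos^n(\theta/2)$.*

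*Proof.* Let $\beta$ be the number of Jordan blocks of $T$, and let $\beta'$ be the number of small ones. Then $p\beta-2^n\le p\beta'$.

Filter the algebra of functions $\{0,1\}^n\to\mathbb F_p$ by degree. Its associated graded algebra is $\Lambda$. Let $H=\sigma_q+P'$ with $\deg P'<q$. For $a\in\mathbb F_p$, multiplication by $H-a$ induces $T$ on $\Lambda$. Its kernel has dimension $N_a=\#\{x:H(x)=a\}$, and the leading form of any element of the kernel is killed by $T$. Hence $N_a\le\beta$. For $b\in\mathbb F_p^\times$ it follows that
$$\Big|\sum_x\psi(bH(x))\Big|=\Big|\sum_a(\beta-N_a)\psi(ba)\Big|\le p\beta-2^n\le p\beta'.\tag{5.1}$$

Write $\zeta^q=\psi(b)$ with $b\in\mathbb F_p^\times$. By Lucas' theorem, $\sigma_q(x)\equiv\lfloor|x|/q\rfloor\pmod p$. Also, every $\mathbb F_p$-valued function of $|x|\bmod q$ is a combination of $\sigma_0,\dots,\sigma_{q-1}$. So the indicator of $|x|\equiv j\pmod q$ is given by a polynomial $I_j$ of degree less than $q$. We have
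$$\zeta^{|x|}=\psi(b\sigma_q(x))\sum_{j=0}^{q-1}\zeta^j\,\frac{\psi(I_j(x))-1}{\psi(1)-1}.$$
Now (5.1) and Proposition 5.2 give
$$|\operatorname{Cor}(P;\zeta)|\le K\cos^n(\theta/2),$$
with $K$ depending only on $p$ and $q$.

Apply this to the sum of $t$ copies of $P$ in disjoint variables, whose correlation is $\operatorname{Cor}(P;\zeta)^t$. Taking $t$-th roots and letting $t\to\infty$ removes $K$. ∎

**Corollary 5.4.** *For $P$ and $\zeta$ as in Theorem 5.3 and real $y$,*
$$e^{-ny/2}\,|\operatorname{Cor}(P;e^y\zeta)|\le\big(\cosh(y/2)-\kappa e^{-|y|/2}\big)^n.$$

*Proof.* Put $r=e^y$. For $x_a\in\{0,1\}$,
$$(r\zeta)^{x_a}=\begin{cases}r\,\zeta^{x_a}+(1-r)\,\mathbf 1_{x_a=0},&r\le1,\\ \zeta^{x_a}+(r-1)\zeta\,\mathbf 1_{x_a=1},&r\ge1.\end{cases}$$
Expand the product over $a$. Each term fixes some of the variables, and Theorem 5.3 applies to the resulting restriction of $P$. Summing the bounds gives
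$$|\operatorname{Cor}(P;r\zeta)|\le\Big(\frac{1+r}2-\kappa\min(1,r)\Big)^n,$$
which is the assertion. ∎

### 5.3. Arbitrary points of the unit circle

**Theorem 5.5.** *Let $\deg P<q$, let $\alpha\in\mathbb R$, and let $\delta$ be the distance from $\alpha$ to $\frac{2\pi}q\mathbb Z$. Put $\eta=\delta^2$ if $\delta\le\theta$, and $\eta=\frac34\theta^2$ otherwise. Then*
$$|\operatorname{Cor}(P;e^{i\alpha})|\le\exp\Big(-\frac{n\eta}8+\frac{n\theta^3}{14}\Big).$$

*Proof.* We may assume that $n\ge1$. The function
$$u(y+i\phi)=\frac1n\log|\operatorname{Cor}(P;e^{y+i\phi})|-\frac y2$$
is subharmonic and at most $|y|/2$.

Let $\phi_1\le\alpha\le\phi_2$ be consecutive elements of $\{j\theta:p\nmid j\}$. These are arguments of primitive $pq$-th roots of unity. On the lines $\phi=\phi_1$ and $\phi=\phi_2$, Corollary 5.4 gives
$$u\le\log\cosh\frac y2-\kappa\Big(1-\tanh\frac{|y|}2\Big)\le\frac{y^2}8-\kappa+\frac{\kappa|y|}2\le ay^2-b,$$
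where
$$a=\frac18+\frac\kappa{4\theta},\qquad b=\kappa\Big(1-\frac\theta4\Big).$$
The last step uses $2|y|\le y^2/\theta+\theta$.

The function $a\big(y^2+(\phi-\phi_1)(\phi_2-\phi)\big)-b$ is harmonic. It dominates $u$ on the two lines, and also throughout the strip between them when $|y|$ is large. By the maximum principle,
$$u(i\alpha)\le a(\alpha-\phi_1)(\phi_2-\alpha)-b.$$

If $\delta<\theta$, the product equals $\theta^2-\delta^2$. If $\delta=\theta$, it is zero. If $\delta>\theta$, then $\phi_2-\phi_1=\theta$ and the product is at most $\theta^2/4$. In every case it is at most $\theta^2-\eta$.

Finally, $\theta^2/8-\theta^4/384\le\kappa\le\theta^2/8$ and $\theta\le\pi$. Therefore
$$u(i\alpha)\le-\frac\eta8+\Big(\frac{\theta^2}8-\kappa\Big)+\frac{\kappa\theta}2\le-\frac\eta8+\frac{\theta^4}{384}+\frac{\theta^3}{16}\le-\frac\eta8+\frac{\theta^3}{14}.\qquad∎$$

*Proof of Theorem 1.4.* Let $\zeta=e^{i\alpha}$ have order $\ell$. Let $q$ be the least power of $p$ with $q>D$ and $q\ge2\ell^2$, so that $q\le2p\ell^2D$.

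Since $\ell\nmid q$, we have $\delta\ge2\pi/(\ell q)=p\theta/\ell$. Hence $\eta\ge2\theta^2/\ell^2$. Also $\theta\le\pi/(2\ell^2)$, so $\theta^3/14\le\theta^2/(8\ell^2)$. Theorem 5.5 now gives
$$|\operatorname{Cor}(P;\zeta)|\le\exp\big(-n\theta^2/(8\ell^2)\big),\qquad\theta\ge\frac{\pi}{p^2\ell^2D}.\qquad∎$$

*Proof of Theorem 1.5.* Here $\alpha=2\pi/3$, $\theta=\pi/q$ and $\delta=2\pi/(3q)$. Theorem 5.5 gives the upper bound, since $\pi^3/14<3$.

For the lower bound, let $\omega$ be the $q$-th root of unity nearest to $e^{i\alpha}$. Then
$$\Big|2^{-n}\sum_xe^{i\alpha|x|}\omega^{-|x|}\Big|=\cos^n(\delta/2).$$
The real and imaginary parts of $\omega^{-|x|}$ are $[-1,1]$-valued functions of $|x|\bmod q$. Each is therefore a convex combination of functions $(-1)^P$ with $P$ symmetric of degree less than $q$. One of these polynomials has correlation at least $\frac12\cos^n(\delta/2)$. ∎

The lower bound holds for odd $p$ and any $\alpha$ too, because the convex hull of the $p$-th roots of unity contains the disc of radius $1/2$. Since $\delta\le\pi/q$, the order $n/D^2$ in Theorem 1.4 is optimal for every $p$.

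## 6. Proof of Lemma 4.1

Let $R=S/(\mathbf f)$, with its grading, and let $G=\bigoplus_iR\tau_i$ with $\deg\tau_i=1-D_i$. The elements $\lambda_j$ define a map $\lambda:R^n\to G$ of degree zero. By the Jacobian criterion, $\lambda$ is surjective away from the origin.

For $j\ge1$, consider the Eagon–Northcott type complex $C_\bullet$ of $\lambda$ [Ei, §A2.6]. It consists of the graded free modules
$$C_i=\textstyle\bigwedge^iR^n\otimes\operatorname{Sym}^{j-i}G\quad(0\le i\le j),$$
$$C_{j+1+l}=\textstyle\bigwedge^{j+c+l}R^n\otimes\big(\bigwedge^cG\otimes\operatorname{Sym}^lG\big)^*\quad(l\ge0).$$
It is exact wherever $\lambda$ is surjective, so its homology has finite length. Since $R$ is Cohen–Macaulay of dimension $d$, the local cohomology spectral sequence shows that $H_0(C_\bullet)$ is a graded subquotient of $H^d_{\mathfrak n}(C_d)$.

If $d\le j$, the generators of $C_d$ have degree at most 0. If $d>j$, then $l=d-j-1\le d-2$, and they have degree at most $w+lw\le(d-1)w$. The module $H^d_{\mathfrak n}(R)$ vanishes above degree $\sum D_i-n=w-d$. Hence $H_0(C_\bullet)$ vanishes in all degrees at least $dw$.

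Thus every homogeneous element of $\operatorname{Sym}^jG$ of degree at least $dw$ lies in $\sum_a\lambda_a\operatorname{Sym}^{j-1}G$. The $\lambda_a$ have degree zero. By induction on $j$, such an element is an $R$-linear combination of products of $j$ of the $\lambda_a$.

Let $h$ be a form of degree $(p-1+d)w$. Then $h\,(\tau_1\cdots\tau_c)^{p-1}$ has degree $dw$, so it is such a combination, with $j=c(p-1)$. Taking the coefficient of $(\tau_1\cdots\tau_c)^{p-1}$ gives $h\in\mathfrak J(\mathbf f)$. ∎

## 7. Final remarks

### 7.1. The characteristic

The form $f=x_1^{p+1}+\dots+x_n^{p+1}$ has an isolated singularity, so $g=n-1$. But $f\in\mathfrak n^{[p]}$, so all its Jordan blocks on $M_q$ have size at most $q/p$. Thus $e_{HK}\ge p$ and $s=0$ for every $n$, and Theorem 1.2 fails for $D=p+1$.

For $p\ge g$, Theorem 1.2(2) determines $\log(e_{HK}-1)$ up to constant factors once $g$ is large. For fixed $p$ and $D\ge3$ we obtain only stretched exponential decay. We do not know whether the decay is exponential in that range.

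### 7.2. Threshold circuits

Let $\ell\ge2$ be prime to $p$, and let $G$ be any Boolean function of the value of a polynomial of degree $D$ over $\mathbb F_p$. By Fourier expansion and Theorem 1.4, the acceptance probabilities of $G$ on the classes $|x|\equiv0$ and $|x|\equiv1\pmod\ell$ differ by $O(\exp(-cn/D^2))$.

If an unweighted threshold of $t$ such functions separates the two classes, these differences sum to at least 1. Hence every $\mathrm{MAJ}\circ\mathrm{MOD}_p\circ\mathrm{AND}_D$ circuit computing $\mathrm{MOD}_\ell$ has top fan-in $\Omega(\exp(cn/D^2))$.

### 7.3. Exact extremizers

Theorem 1.5 shows that symmetric polynomials attain the optimal exponential rate up to a factor $1+O(1/q)$. It does not prove the exact extremality conjectured in [IPV].

## References

[AE] I. Aberbach, F. Enescu, *Lower bounds for Hilbert–Kunz multiplicities in local rings of fixed dimension*, Michigan Math. J. 57 (2008).

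[AH] T. Ananyan, M. Hochster, *Small subalgebras of polynomial rings and Stillman's conjecture*, J. Amer. Math. Soc. 33 (2020).

[Bo] J. Bourgain, *Estimation of certain exponential sums arising in complexity theory*, C. R. Math. Acad. Sci. Paris 340 (2005).

[BS] B. Bhatt, A. Singh, *The F-pure threshold of a Calabi–Yau hypersurface*, Math. Ann. 362 (2015).

[BTK] N. G. de Bruijn, C. van Ebbenhorst Tengbergen, D. Kruyswijk, *On the set of divisors of a number*, Nieuw Arch. Wiskunde 23 (1951).

[C+] E. Chattopadhyay, P. Hatami, C. H. Lee, S. Lovett, A. Tal, E. Viola, *Exponential correlation bounds for polynomials*, preprint (cited from memory; details not verified).

[CR] J. Castillo-Rey, *Strong Watanabe–Yoshida conjecture for complete intersections*, arXiv:2506.09019.

[Ei] D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.

[ES] F. Enescu, K. Shimomoto, *On the upper semi-continuity of the Hilbert–Kunz multiplicity*, J. Algebra 285 (2005).

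[EY] F. Enescu, Y. Yao, *The lower semicontinuity of the Frobenius splitting numbers*, Math. Proc. Cambridge Philos. Soc. 150 (2011).

[Fr] P. Frankl, *Intersection theorems and mod p rank of inclusion matrices*, J. Combin. Theory Ser. A 54 (1990).

[HM] C. Han, P. Monsky, *Some surprising Hilbert–Kunz functions*, Math. Z. 214 (1993).

[IPV] P. Ivanov, L. Pavlovic, E. Viola, *On correlation bounds against polynomials*, Computational Complexity Conference, 2023.

[Ka] Y. Kahane, *A proof of a conjecture of Watanabe–Yoshida via Ehrhart theory*, arXiv:2512.20442.

[Ku] E. Kunz, *On Noetherian rings of characteristic p*, Amer. J. Math. 98 (1976).

[KZ] D. Kazhdan, T. Ziegler, *Properties of high rank subvarieties of affine spaces*, Geom. Funct. Anal. 30 (2020).

[Me] C. Meng, *Analysis in Hilbert–Kunz theory*, preprint, 2025.

[MR] L. Mattner, B. Roos, *Maximal probabilities of convolution powers of discrete uniform distributions*, Statist. Probab. Lett. 78 (2008).

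[PSSY] I. Pak, B. Shapiro, I. Smirnov, K. Yoshida, *Hilbert–Kunz multiplicity of quadrics via Ehrhart theory*, arXiv:2508.17915.

[Ra] A. Razborov, *Lower bounds on the size of bounded depth circuits over a complete basis with logical addition*, Math. Notes 41 (1987).

[Sm] R. Smolensky, *Algebraic methods in the theory of lower bounds for Boolean circuit complexity*, STOC, 1987.

[Tu] K. Tucker, *F-signature exists*, Invent. Math. 190 (2012).

[VW] E. Viola, A. Wigderson, *Norms, XOR lemmas, and lower bounds for polynomials and protocols*, Theory Comput. 4 (2008).

[Wi] R. M. Wilson, *A diagonal form for the incidence matrices of t-subsets vs. k-subsets*, European J. Combin. 11 (1990).

[WY] K. Watanabe, K. Yoshida, *Hilbert–Kunz multiplicity of three-dimensional local rings*, Nagoya Math. J. 177 (2005).
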